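# Exact velocity, ballisticity and condition (T) for random walks in Dirichlet environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the random walk in an i.i.d. Dirichlet environment on $\mathbb Z^d$, $d\ge2$, with arbitrary non-symmetric weights. We prove an exact formula for its velocity. We show that the walk is ballistic if and only if the trap parameter $\kappa$ exceeds $1$, which settles the remaining case $d=2$. We also prove that Sznitman's condition (T) always holds.

## 1. Introduction

Fix a weight $\alpha_e>0$ for each of the $2d$ unit vectors $e$ of $\mathbb Z^d$, and put
$$\bar\alpha=\sum_e\alpha_e,\qquad \Delta=\sum_e\alpha_e\,e,\qquad \kappa=2\bar\alpha-\max_e(\alpha_e+\alpha_{-e}).$$
Under $\mathbb P$, the vectors $(\omega(x,x+e))_e$, $x\in\mathbb Z^d$, are independent Dirichlet vectors with parameters $(\alpha_e)$. Let $P_x^\omega$ be the law of the Markov chain $(X_n)$ in the environment $\omega$ started at $x$, and let $G$ be its Green function. The annealed law is $P=\mathbb E P_0^\omega$, with expectation $E$.

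### Previous results

Enriquez and Sabot [ES] proved that $X_n/n\to v\ne0$ if $\alpha_e>1+\alpha_{-e}$ for some $e$. They also showed that $|(\bar\alpha-1)v-\Delta|_\infty\le1$, and expanded $v$ for large weights. The best later results that I know are as follows.

* Tournier [T1] proved Kalikow's condition, hence (T) and ballisticity, when $|\Delta|_1>1$. He also proved that $v=0$ when $\kappa\le1$. Bouchet, Ramírez and Sabot [BRS] proved a polynomial form of (T) when one weight is small enough in terms of the others.
* If $\Delta\neq0$, the walk is directionally transient with asymptotic direction $\Delta$ [ST1, T2]. This uses the zero–one laws of [ZM, B].
* For $d\ge3$, Sabot proved that $\mathbb E\,G(0,0)^s<\infty$ exactly when $s<\kappa$ [S1], and that the walk is ballistic exactly when $\Delta\ne0$ and $\kappa>1$ [S2]. The same ballisticity criterion is conjectured for $d=2$ in [ST2, §4].
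* Bouchet, Sabot and dos Santos [BSS] proved a quenched invariance principle when $\kappa>2$ and $|\Delta|_1>1$. They conjectured that the conditions $(T)_\gamma$ hold whenever $\Delta\ne0$.
* A recent preprint [O] proves that directional transience implies ballisticity in *uniformly elliptic* i.i.d. environments. Dirichlet environments are not uniformly elliptic, and for them this implication fails when $\kappa\le1$.

### New results

**Theorem.** *Let $d\ge2$ and $\Delta\ne0$.*

**(a)** *$P$-almost surely,*
$$\lim_{n\to\infty}\frac{X_n}{n}=v=\frac{\Delta}{\bar\alpha-1+\mathbb E\,G(0,0)},$$
*where the right side is $0$ if $\mathbb E\,G(0,0)=\infty$.*

**(b)** *For $s>0$, $\mathbb E\,G(0,0)^s<\infty$ if and only if $s<\kappa$. Hence $v\neq0$ if and only if $\kappa>1$.*

**(c)** *For every unit vector $\ell\in\mathbb R^d$ with $\ell\cdot\Delta>0$, there are $c,C>0$ such that*
$$P\big(\exists n:\ X_n\cdot\ell\le-L\big)\le C\exp(-cL)\qquad(L>0).$$
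*In particular, condition (T) holds in every such direction.*

To my knowledge, (a) and (c) are new in every dimension $d\ge2$, and (b) is new for $d=2$. Both conjectures above follow.

Part (a) replaces the bounds of [ES] by an identity. The terms of $\mathbb E\,G(0,0)=\sum_nP(X_n=0)$ are explicit rational functions of the weights. Keeping only $n=0,2$ gives
$$|v|<\frac{|\Delta|}{\bar\alpha+\bar\alpha^{-2}\sum_e\alpha_e\alpha_{-e}}.$$
Thus the slowdown relative to the mean drift $\Delta/\bar\alpha$, found in [ES] for large weights, occurs for all weights.

**Corollary.** *Let $d\ge2$, $\Delta\ne0$ and $\kappa>2$. For almost every $\omega$, the process $(X_{\lfloor nt\rfloor}-ntv)/\sqrt n$ converges in law under $P_0^\omega$ to a Brownian motion with deterministic nondegenerate covariance.*

*Proof.* Condition (T) is equivalent to an exponential moment for the radius of the walk up to its first regeneration time $\tau_1$. This is [Sz, Theorem 1.1], whose proof does not use uniform ellipticity, as noted in [BSS]. Under (T), $E\tau_1^s<\infty$ for $s<\kappa$ ([BRS, Theorem 1]; see [BSS, §2]). By [BSS, Theorem 1.1], (T) and a moment of $\tau_1$ of order greater than $2$ give the conclusion. ∎

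### Notation and quoted facts

By symmetry we assume $\alpha_{e_1}>\alpha_{-e_1}$, and we call $x\cdot e_1$ the *level* of $x$. Let $Q_r=[-r,r]^d\cap\mathbb Z^d$. We write $H_U$ and $H_U^+$ for the first times $n\ge0$ and $n\ge1$ at which $X_n\in U$. The exit time of $D$ is $T_D$, and $G_D$ is the Green function killed at $T_D$. Constants $c,C>0$ may change from line to line.

The proof of the Theorem uses four known facts.

**(F1)** [T2] Almost surely $|X_n|\to\infty$ and $X_n/|X_n|\to\Delta/|\Delta|$.

If $\ell\cdot\Delta>0$, the minimum of $X_n\cdot\ell$ is therefore attained. The Markov property and translation invariance then give $P(X_n\cdot\ell\ge0\ \forall n)>0$. Also, for some $K=K(\ell)$,
$$P\big(X\text{ reaches }\{x\cdot\ell\ge L\}\text{ before leaving }Q_{KL}\big)\to1\quad(L\to\infty).\tag{1}$$

**(F2)** [SZ] Let $\mathcal N=\{X_n\cdot e_1\ge0\ \forall n\}$, $p=P(\mathcal N)>0$ and $\bar P=P(\cdot\mid\mathcal N)$. Let $\tau_1<\tau_2<\cdots$ be the times $n\ge1$ such that $X_k\cdot e_1<X_n\cdot e_1\le X_m\cdot e_1$ for all $k<n\le m$. They are a.s. finite. Under $P$, the path $X_{\tau_1+\cdot}-X_{\tau_1}$ has law $\bar P$ and is independent of the path up to $\tau_1$. Under $\bar P$, the translated pieces between the times $0,\tau_1,\tau_2,\dots$ are i.i.d.

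**(F3)** ([T1]; see [ST2, §4].) $\mathbb E\,G_D(0,0)^s<\infty$ for all finite $D\ni0$ if and only if $s<\kappa$.

**(F4)** [Bo] A log-concave probability measure on $\mathbb R$ satisfies a Poincaré inequality. By tensorization, a product of such measures does too, with the largest of their constants.

## 2. Time reversal and regeneration

Take independent Gamma variables $\gamma(x,x+e)$ of shape $\alpha_e$ and scale $1$. Put $\gamma_x=\sum_e\gamma(x,x+e)$ and $\gamma_U=\sum_{x\in U}\gamma_x$. We realize the environment as $\omega(x,y)=\gamma(x,y)/\gamma_x$. Let $\check{\mathbb P}$ be the law with weights $\check\alpha_e=\alpha_{-e}$.

Let $V$ be finite. A *path through $V$* is a nearest-neighbour path $\sigma=(\sigma_0,\dots,\sigma_n)$, $n\ge1$, whose endpoints are outside $V$ and whose other vertices are in $V$. Its weight is
$$w(\sigma)=\gamma(\sigma_0,\sigma_1)\prod_{k=1}^{n-1}\omega(\sigma_k,\sigma_{k+1}).$$
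For a family $\Gamma$ of such paths, $w(\Gamma)$ is its total weight and $\check\Gamma$ is the family of reversed paths. The paths through $V$ starting at $x$ have total weight $\gamma_x$.

The next lemma is a form of Sabot's time-reversal property [S1], proved as in [ST1, ST2].

**Lemma 1.** *Let $\Gamma_1,\dots,\Gamma_m$ be families of paths through $V$ with endpoints in a finite set. The law of $(w(\Gamma_i))_i$ under $\mathbb P$ equals the law of $(w(\check\Gamma_i))_i$ under $\check{\mathbb P}$.*

*Proof.* Write $(a)_k=a(a+1)\cdots(a+k-1)$. Suppose that finitely many paths $\sigma^j$ together cross the edge $(x,y)$ exactly $N(x,y)$ times, and visit $z\in V$ exactly $N(z)$ times. Then
$$\mathbb E\prod_jw(\sigma^j)=\frac{\prod_{(x,y)}(\alpha_{y-x})_{N(x,y)}}{\prod_{z\in V}(\bar\alpha)_{N(z)}}.$$
This is unchanged when both the paths and the weights are reversed. So the two vectors have the same joint moments. Their coordinates are bounded by finite sums of Gamma variables, so these moments determine their laws. ∎

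For finite $D$ and $y\in D$, let $\mu_D(y)=\sum_{x\notin D,\,x\sim y}\gamma(x,y)$. For $\emptyset\ne U\subset D$, define the *inflow* and *outflow*
$$F_D(U)=\sum_{y\in D}\mu_D(y)P_y^\omega(H_U<T_D),\qquad O_D(U)=\sum_{z\in U}\gamma_zP_z^\omega(T_D<H_U^+).$$
The inflow is increasing and subadditive in $U$. It depends only on the variables $\gamma(x,\cdot)$ with $x\notin U$.

**Lemma 2.** *The variables $F=F_D(U)$ and $O=O_D(U)$ have the same law, and*
$$\mathbb E[F\exp(-tO)]=(1+t)\,\mathbb E[O\exp(-tO)]\qquad(t\ge0).\tag{2}$$
*In particular, $F_D(\{z\})$ is stochastically dominated by $\gamma_0$.*

*Proof.* Among the paths through $D\setminus U$, those from $U$ to $D^c$ have weight $O$, and those from $D^c$ to $U$ have weight $F$. Those from $U$ to $U$ have weight $W=\gamma_U-O$. By Lemma 1, $(O,F,W)$ under $\mathbb P$ has the law of $(F,O,W)$ under $\check{\mathbb P}$.

Tilting by $\exp(-t\gamma_U)$ divides the Gamma variables at $U$ by $1+t$. This divides $O$ and $W$ by $1+t$ and leaves $F$ unchanged. Hence, for $i,j\in\{0,1\}$,
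$$\mathbb E[O^iF^j\exp(-tO)]=(1+t)^{-\bar\alpha|U|-i}\,\mathbb E\Big[O^iF^j\exp\frac{tW}{1+t}\Big],$$
and the same holds under $\check{\mathbb P}$.

Taking $i=j=0$ shows that $O$ has the same law under $\mathbb P$ and $\check{\mathbb P}$. So $F$ and $O$ have the same law. The display also gives $\mathbb E[F\exp(-tO)]=(1+t)\check{\mathbb E}[O\exp(-tO)]$, which proves (2). ∎

**Lemma 3.** *Let $Y=|\{X_n:n<\tau_1\}|$ and $\psi(z)=\bar P(H_z<\infty)$. Then $\bar EY<\infty$, and $\psi(z)\le C|z|^{-1/3}$ for $z\ne0$.*

*Proof.* Let $\mathbb H=\{x\cdot e_1\ge0\}$ and $j\ge0$. Apply $\mathbb E F_D(\{je_1\})\le\bar\alpha$ with $D=\mathbb H\cap Q_m$, and let $m\to\infty$. This gives
$$\alpha_{e_1}\sum_{y\cdot e_1=0}\mathbb EP_y^\omega(H_{je_1}<T_{\mathbb H})\le\bar\alpha.$$
By translation invariance,
$$\sum_{z\cdot e_1=j}\psi(z)\le K_0:=\frac{\bar\alpha}{p\,\alpha_{e_1}}.\tag{3}$$

Let $N_j$ be the number of regeneration levels in $\{1,\dots,j\}$. Under $P$, each positive level is a regeneration level with probability $p$. By the renewal law of large numbers, $N_j/j$ tends to the same constant under $P$ and $\bar P$, and this constant must be $p$.

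Under $\bar P$, the pieces visit disjoint sets, of i.i.d. sizes $Y_1,Y_2,\dots$. So at least $Y_1+\dots+Y_{N_j}$ sites of level less than $j$ are visited. Fatou's lemma and (3) give $p\,\bar EY\le K_0$.

The first $k$ pieces stay within distance $Y_1+\dots+Y_k$ of $0$. Therefore
$$\psi(z)\le k\,\bar EY/|z|+\bar E\,\psi(z-X_{\tau_k}).$$
Since $d\ge2$, the $\bar P$-law of $X_{\tau_1}$ is a mixture in which the uniform law on $\{e_1,e_1+e_2\}$ has positive weight. Condition on which of the first $k$ increments come from this component, say $m$ of them, and on the values of the others. Then $X_{\tau_k}$ lies on a fixed level, and its atoms are at most $C(m+1)^{-1/2}$. Since $m$ is binomial, (3) gives $\bar E\psi(z-X_{\tau_k})\le Ck^{-1/2}$. Take $k=\lceil|z|^{2/3}\rceil$. ∎

Since $\bar EY<\infty$, we have $Y_k/k\to0$. The strong law now gives $X_n/n\to v:=\bar EX_{\tau_1}/\bar E\tau_1$ almost surely, with $v=0$ if $\bar E\tau_1=\infty$.

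## 3. The velocity: proof of (a)

Let $\xi_j=X_j-X_{j-1}$ and $g=\mathbb E\,G(0,0)$. Put
$$a_n=\bar\alpha+\sum_{j=1}^n1_{\{X_j=0\}},\qquad b_n=\bar\alpha+\sum_{k=0}^{n-1}1_{\{X_k=X_n\}},\qquad M_n=\sum_{j=1}^n1_{\{X_j=0\}}\xi_j .$$
For a path $\sigma$ of length $n$ from $0$, let $N(x,y)$ count its edge crossings, and let $N(z)$ count its visits to $z$ at times $0,\dots,n$. The Dirichlet moment formula gives
$$\frac{P((X_0,\dots,X_n)=\sigma)}{b_n(\sigma)}=\frac{\prod_{(x,y)}(\alpha_{y-x})_{N(x,y)}}{\prod_z(\bar\alpha)_{N(z)}}.\tag{4}$$

Let $\sigma^*_k=\sigma_n-\sigma_{n-k}$ be the path with the same increments in the opposite order. This involution sends the site $z$ to $\sigma_n-z$, and sends edges bijectively to edges of the same direction. It therefore preserves (4). For every function $\Phi$ of the first $n$ steps, we obtain
$$E[\Phi(X)/b_n]=E[\Phi(X^*)/b_n].$$

First take $\Phi=b_n$, for which $\Phi(X^*)=a_n$. Then take
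$$\Phi=\Delta+\sum_{k<n}1_{\{X_k=X_n\}}\xi_{k+1}.$$
For this choice, $\Phi/b_n=E[\xi_{n+1}\mid X_0,\dots,X_n]$ and $\Phi(X^*)=\Delta+M_n$. The two choices give
$$1=E[a_n/b_n],\qquad E\,\xi_{n+1}=E[(\Delta+M_n)/b_n].\tag{5}$$

The annealed probability of a closed path is invariant under cyclic permutations of its increments. Hence $E[\xi_j;X_j=0]=j^{-1}E[X_j;X_j=0]=0$, and so $EM_n=0$.

Let $B_N=N^{-1}\sum_{n<N}1/b_n$. For $n\ge\tau_1$, $b_n$ depends only on the path after $\tau_1$. So $B_N$ differs by at most $C\min(1,\tau_1/N)$ from the same functional of that path. By (F2), for every integrable $Z$ determined by the path up to $\tau_1$,
$$E[ZB_N]-EZ\cdot\bar EB_N\to0.\tag{6}$$
The sequences $a_n$ and $M_n$ are constant after $\tau_1$, and $Ea_\infty=\bar\alpha-1+g$.

Suppose $g<\infty$. Then $a_n$ and $M_n$ converge in $L^1$. Average (5) over $n<N$ and use (6). The first identity gives $\bar EB_N\to1/(\bar\alpha-1+g)$. The second then gives $EX_N/N\to\Delta/(\bar\alpha-1+g)$. By bounded convergence, this limit is $v$.

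Suppose $g=\infty$. From $E[(a_n\wedge K)/b_n]\le1$ and (6), we get $\limsup\bar EB_N\le1/E[a_\infty\wedge K]$ for every $K$. Thus $\bar EB_N\to0$, and $EB_N\to0$ by (6). At every first visit to a site, $b_n=\bar\alpha$. So $B_N\ge|X_{N-1}|/(\bar\alpha N)$, and $v=0$. ∎

## 4. Large sets are not traps: proof of (b)

For finite $U$, let
$$\operatorname{Cap}(U)=\sum_{z\in U}\gamma_zP_z^\omega(H_U^+=\infty).$$
This is the decreasing limit of $O_D(U)$ as $D\uparrow\mathbb Z^d$. Put $\beta=1/(6d+2)$.

**Proposition 4.** *There is $c_0>0$ such that, for all finite $D\supset U\ne\emptyset$ and all $x>0$,*
$$\mathbb P(F_D(U)\le x)\le\mathbb P(\operatorname{Cap}(U)\le x)\le3\,x^{c_0|U|^\beta}.$$

*Proof.* The first inequality follows from Lemma 2. Keep the notation $O,F,W$ of that lemma, and let $I(t)=-\log\mathbb E\exp(-tO)$. For $t>0$, let $\mathbb P_t$ have density $\exp(I(t)-tO)$ with respect to $\mathbb P$. By (2),
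$$\mathbb E_tO=I'(t),\qquad\mathbb E_tF=(1+t)I'(t).\tag{7}$$
We will show that the tilt cannot make the inflow small. By (7), this forces $I$ to grow.

*Step 1: the tilt acts only on a random set.* Under $\mathbb P_t$, given the Gamma variables, let $\Pi$ be a Poisson process of intensity $tw$ on the paths from $U$ to $U$ through $D\setminus U$. Its total intensity is $tW<\infty$. Let $S\subset D$ be the union of $U$ and the vertices of the paths in $\Pi$.

The joint law of the Gamma variables and the multiplicities $(m_\sigma)$ of $\Pi$ is
$$\exp(I(t)-tO-tW)\prod_\sigma\frac{(t\,w(\sigma))^{m_\sigma}}{m_\sigma!}\;\mathbb P(d\gamma).$$
Since $O+W=\gamma_U$, this density involves only the variables at sites of $S$. So, given $\Pi$, the variables at sites outside $S$ have their original law. The inflow into $S$ depends only on those variables.

For each deterministic $S_0$ with $U\subset S_0\subset D$, we have $F_D(S_0)\ge F$. Under $\mathbb P$, $F$ has the law of $O$. Conditioning on $\Pi$ therefore gives
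$$\mathbb E_t\exp(-\lambda F_D(S))\le\exp(-I(\lambda))\qquad(\lambda\ge0).\tag{8}$$

*Step 2: comparing $F_D(S)$ with $F$.* Let $0<\varepsilon\le1/2$, $h(z)=P_z^\omega(H_U<T_D)$ and $B=\{z\in D:h(z)\le\varepsilon\}$. For $z\in B$, let $m(z)$ be the weight of the paths from $U$ to $z$ through $D\setminus(U\cup B)$.

Decompose at the first visit to $B$. The paths from $U$ to $U$ through $D\setminus U$ that meet $B$ have weight
$$\sum_{z\in B}m(z)h(z)\le2\varepsilon\sum_{z\in B}m(z)(1-h(z))\le2\varepsilon O.$$
So, given the Gamma variables, $S\cap B=\emptyset$ with probability at least $\exp(-2\varepsilon tO)$. On this event, the strong Markov property gives $F\ge\varepsilon F_D(S)$.

Use (8) with $\lambda=\varepsilon^2$, then Jensen's inequality and (7):
$$\exp(-I(\varepsilon^2))\ge\mathbb E_t\exp(-2\varepsilon tO-\varepsilon F)\ge\exp\big(-3\varepsilon(1+t)I'(t)\big).$$
Integrating in $t$, we obtain
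$$I(t)\ge\frac{I(\varepsilon^2)}{3\varepsilon}\log(1+t).\tag{9}$$

*Step 3: choosing $\varepsilon$.* Fix a large constant $K$. By greedy selection, $U$ contains a set $U_0$ of $m\ge\max(1,c|U|^{1/(3d+1)})$ points at mutual distances at least $Km^3$.

Consider a walk that steps from $z\in U_0$ to $z+e_1$ and never returns to the level of $z$. Lemma 3 bounds its probability of hitting each other point of $U_0$. For $K$ large, this gives
$$\mathbb E\,O_D(U_0)\ge m\,\alpha_{e_1}p\,\big(1-Cm(Km^3-1)^{-1/3}\big)\ge cm.$$
Also $\mathbb E\,O_D(U_0)^2\le\mathbb E\gamma_{U_0}^2\le Cm^2$.

Take $\varepsilon=c_1/\sqrt m$ with $c_1$ a small constant. By Lemma 2 and the monotonicity of the inflow,
$$\exp(-I(\varepsilon^2))\le\mathbb E\exp(-\varepsilon^2O_D(U_0))\le1-cc_1^2+Cc_1^4<1.$$
So $I(\varepsilon^2)$ is bounded below uniformly in $U$ and $D$. By (9),
$$\mathbb E\exp(-tO_D(U))\le(1+t)^{-c_0|U|^\beta}.$$
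Let $D\uparrow\mathbb Z^d$, and apply Markov's inequality with $t=1/x$. ∎

For an integer $R\ge1$, define
$$\theta_R(z)=P_z^\omega\big(X_n\ne z\text{ for all }n\ge T_{z+Q_R}\big).$$

**Proposition 5.** *For all $\varepsilon>0$,*
$$\mathbb P(\theta_R(0)\le\varepsilon)\le6\,(2d)^R\,(4\bar\alpha R\varepsilon)^{c_0R^\beta}.$$
*In particular, for each $q<\infty$, $\mathbb E\,\theta_R(0)^{-q}<\infty$ when $R$ is large enough.*

*Proof.* Let $f(x)=P_x^\omega(H_0=\infty)$. Then $f(X_n)$ is a bounded submartingale, and $E_0^\omega f(X_{T_{Q_R}})=\theta_R(0)$.

Suppose $\theta_R(0)\le\varepsilon$. By Doob's inequality, some path from $0$ to $Q_R^c$ stays in $\{f<2\varepsilon\}$. Let $U$ consist of the first $R$ vertices of its loop erasure. The probability $P_z^\omega(H_U^+=\infty)$ is at most $f(z)$ for $z\in U\setminus\{0\}$, and at most $\theta_R(0)$ for $z=0$. Hence $\operatorname{Cap}(U)\le2\varepsilon\gamma_U$.

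There are at most $(2d)^R$ possible sets $U$. For a fixed one, $\operatorname{Cap}(U)/\gamma_U$ is independent of $\gamma_U$, because a normalized Gamma vector is independent of its sum. Also $\mathbb P(\gamma_U\le2\bar\alpha R)\ge1/2$. Thus
$$\mathbb P(\operatorname{Cap}(U)\le2\varepsilon\gamma_U)\le2\,\mathbb P(\operatorname{Cap}(U)\le4\bar\alpha R\varepsilon),$$
and Proposition 4 applies. ∎

*Proof of (b).* The strong Markov property gives $G(0,0)=G_{Q_R}(0,0)/\theta_R(0)$. Let $s<s'<\kappa$. By (F3), the numerator is in $L^{s'}$ for every $R$. For large $R$, Proposition 5 and Hölder's inequality give $G(0,0)\in L^s$. For $s\ge\kappa$, the moment is infinite by (F3). The statement about $v$ follows from (a). ∎

## 5. Good starting points are dense

We turn to (c). Fix a unit vector $\ell$ with $\ell\cdot\Delta>0$, and call $x\cdot\ell$ the *height* of $x$. For large $L$, put
$$\mathcal D=\{x\in Q_{2L^2}:-\sqrt L<x\cdot\ell<2L\}.$$
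Call $y$ a *launch site* if
$$P_y^\omega\big((X_{T_{y+\mathcal D}}-y)\cdot\ell\ge2L\big)\ge p/4.$$

**Proposition 6.** *Fix $M>0$ and $0<\eta<1/4$. Let $n=\lfloor L^\eta\rfloor$ and $A=Q_n\cap\{x\cdot e_1=0\}$. For large $L$, with probability at least $1-L^{-M}$, the set $A$ contains at least $p|A|/4$ launch sites.*

*Proof.* Define
$$D=\{x\in Q_{L^2}:x\cdot e_1\ge0,\ -\tfrac12\sqrt L<x\cdot\ell<3L\},$$
$$u(x)=P_x^\omega(X_{T_D}\cdot\ell\ge3L),\qquad Z=\sum_{y\in A}u(y).$$
For large $L$, every $y\in A$ with $u(y)\ge p/4$ is a launch site. By (1) and the a.s. finiteness of $\inf_kX_k\cdot\ell$, we have $\mathbb Eu(y)\ge p-o(1)$ uniformly in $y\in A$. It therefore suffices to prove
$$\mathbb P(|Z-\mathbb EZ|\ge p|A|/4)\le L^{-M}.\tag{10}$$

*A moment inequality.* View $Z$ as a bounded smooth function of the variables $\log\gamma(z,z+e)$, $z\in D$. These are independent, with log-concave densities proportional to $\exp(\alpha_es-\exp s)$.

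Apply (F4) to $|Z-\mathbb EZ|^q$ and use Hölder's inequality. For $q\ge2$, this gives
$$\|Z-\mathbb EZ\|_{2q}^2\le\|Z-\mathbb EZ\|_q^2+Cq^2\|\nabla Z\|_{2q}^2.$$
By induction, for $q$ a power of $2$,
$$\mathbb E|Z-\mathbb EZ|^{2q}\le C_q\,\mathbb E|\nabla Z|^{2q},\tag{11}$$
where $C_q$ does not depend on $L$.

*The gradient.* Let $f_z=\sum_{y\in A}P_y^\omega(H_z<T_D)$. Differentiating the harmonic equation for $u$ gives
$$\frac{\partial Z}{\partial\log\gamma(z,z+e)}=f_z\,G_D(z,z)\,\omega(z,z+e)\,(u(z+e)-u(z)).$$
Fix $R$ and let $D_z=D\cap(z+Q_R)$. By the strong Markov property, $G_D(z,z)\le G_{D_z}(z,z)/\theta_R(z)$.

Let $\mathcal E_e$ be the event that the last departure from $z$ before $T_{D_z}$ is to $z+e$. Decompose at this departure, and use optional stopping at $H_z\wedge T_{D_z}$ for the walk started at $z+e$. We get
$$G_{D_z}(z,z)\,\omega(z,z+e)\,(u(z+e)-u(z))=E_z^\omega\big[u(X_{T_{D_z}})-u(z);\mathcal E_e\big].$$
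The events $\mathcal E_e$ are disjoint. By Cauchy–Schwarz,
$$|\nabla Z|^2\le\sum_{z\in D}\frac{f_z^2V_z}{\theta_R(z)^2},\qquad V_z:=E_z^\omega\big[(u(X_{T_{D_z}})-u(z))^2\big].$$

The martingale $u(X_{k\wedge T_D})$ has orthogonal increments. The strong Markov property at $H_z$ thus gives
$$P_y^\omega(H_z<T_D)\,V_z\le E_y^\omega\sum_{k<T_D}1_{\{X_k\in z+Q_R\}}\big(u(X_{k+1})-u(X_k)\big)^2.$$
Sum over $z\in D$ and $y\in A$. Since $0\le u\le1$, we obtain $\sum_zf_zV_z\le|Q_R||A|$. Hence
$$|\nabla Z|^2\le|Q_R|\,|A|\,\max_{z\in D}f_z\,\theta_R(z)^{-2}.\tag{12}$$

*Conclusion.* For $y\in A$, we have $y-e_1\notin D$. So $\alpha_{e_1}f_z$ is at most the conditional expectation of $F_D(\{z\})$ given the environment in $D$. By Lemma 2, each moment of $f_z$ is bounded uniformly in $z$ and $L$.

Given $q$, choose $R$ with $\mathbb E\,\theta_R(0)^{-4q}<\infty$. Then (12) and Cauchy–Schwarz give $\mathbb E|\nabla Z|^{2q}\le C_q|A|^q|D|$. By (11), the probability in (10) is at most $C_q|D||A|^{-q}\le C_q'L^{2d-\eta q}$. Take $q$ large. ∎

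## 6. The walk finds a launch site

Let $\mathcal L$ be the set of launch sites, and let $r=\lfloor\sqrt L\rfloor$. The next proof uses a discrete Caccioppoli inequality, with the inflow as reference measure.

**Proposition 7.** *For every $M>0$ and all large $L$,*
$$\mathbb P\big(P_0^\omega(H_{\mathcal L}<T_{Q_r})<1/2\big)\le L^{-M}.$$

*Proof.* Let $\rho=L^{-1/20}$. For $j\le r$, call $z\in Q_j$ *$j$-bad* if $F_{Q_j}(\{z\})<\rho$ or $\min_e\omega(z,z+e)<\rho$. Otherwise call it *$j$-good*.

*A likely event.* Consider a fixed set $U\subset Q_j$ of $k$ sites. If they all have inflow less than $\rho$, then $F_{Q_j}(U)\le k\rho$. By Proposition 4, this has probability at most $3(k\rho)^{c_0k^\beta}$. By independence, they all have a transition probability less than $\rho$ with probability at most $(C\rho^{\min_e\alpha_e})^k$.

Fix $k$ so large that both bounds are $O(L^{-M-d-2})$. Then set $\eta=1/(20dk)$, and take $n$ and $A$ as in Proposition 6. For $x$ in the outer boundary $\partial Q_j$, put
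$$\nu_j(x)=\sum_y\mu_{Q_j}(y)P_y^\omega(X_{T_{Q_j}}=x).$$
This is the weight of a family of paths through $Q_j$ ending at $x$. By Lemma 1, it is stochastically dominated by $\gamma_0$.

For large $L$, with probability at least $1-L^{-M}$, the following hold for all $j\le r$ and $z\in Q_r$:

1. The set $(z+Q_{2n})\cap Q_j$ contains fewer than $2k$ sites that are $j$-bad.
2. The set $z+A$ contains at least $2k$ launch sites.
3. $\nu_j\le1/\rho$ on $\partial Q_j$.

For property 1, the union bound has at most $(r+1)|Q_r||Q_{2n}|^k=O(L^{d+1})$ terms. Property 2 follows from Proposition 6 with a larger $M$, and property 3 from the Gamma tail. We fix an environment with these three properties.

*An energy bound.* Let $f(x)=P_x^\omega(T_{Q_r}\le H_{\mathcal L})$. On $Q_r$, this function is nonnegative and subharmonic, and it vanishes at launch sites. Put
$$m_j=\sum_{z\in Q_j}f(z)^2,\qquad|\nabla f|^2(z)=\sum_e(f(z+e)-f(z))^2.$$
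For $z\in Q_r$, subharmonicity gives
$$\sum_e\omega(z,z+e)f(z+e)^2-f(z)^2\ge\sum_e\omega(z,z+e)(f(z+e)-f(z))^2.$$

Let $j<r$. Multiply this inequality by $\sum_y\mu_{Q_j}(y)G_{Q_j}(y,z)$, which is at least $F_{Q_j}(\{z\})$, and sum over $z\in Q_j$. By Dynkin's formula, the sum of the left sides is at most $\sum_x\nu_j(x)f(x)^2$. Therefore
$$\rho^2\sum_{z\ j\text{-good}}|\nabla f|^2(z)\le\rho^{-1}(m_{j+1}-m_j).\tag{13}$$

*A Poincaré bound.* Let $2n\le j<r$ and $z\in Q_{j-2n}$. For large $L$ we have $n\ge2k$. By property 1, some sphere $\{x:|x-z|_\infty=i\}$ with $n<i\le2n$ consists of $j$-good sites. This sphere is connected, since $d\ge2$. By the maximum principle, it contains a point $x^*$ with $f(x^*)\ge f(z)$.

By properties 1 and 2, there is a launch site $y\in z+A$ such that the segment $\{y+te_1:0\le t\le2n\}$ consists of $j$-good sites. This segment meets the sphere. So a self-avoiding path of $j$-good sites in $z+Q_{2n}$ joins $x^*$ to $y$. Since $f(y)=0$, Cauchy–Schwarz gives
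$$f(z)^2\le|Q_{2n}|\sum_{x\in z+Q_{2n},\ x\ j\text{-good}}|\nabla f|^2(x).$$
Sum over $z\in Q_{j-2n}$ and use (13):
$$m_{j-2n}\le K(m_{j+1}-m_j),\qquad K:=\lceil|Q_{2n}|^2\rho^{-3}\rceil\le CL^{1/4}.$$

Summing over $K$ consecutive values of $j$ gives $m_{i+2n+K}\ge2m_i$ whenever $i\ge0$ and $i+2n+K\le r$. Thus, for large $L$,
$$f(0)^2=m_0\le|Q_r|\,2^{-\lfloor r/(2n+K)\rfloor}\le1/4.\qquad∎$$

Define
$$\pi(L)=P\big(X\cdot\ell\text{ enters }(-\infty,-L]\text{ before }[L,\infty)\big).$$

**Proposition 8.** *For every $M>0$, $\pi(L)\le L^{-M}$ for all large $L$.*

*Proof.* By Proposition 7 and a union bound, outside an event of probability at most $L^{-M-1}$, every $x\in Q_{L^3}$ satisfies $P_x^\omega(H_{\mathcal L}<T_{x+Q_r})\ge1/2$. Fix such an environment, and split the walk into successive trials.

A trial started at $x$ runs until time $H_{\mathcal L}\wedge T_{x+Q_r}$. If the walk is then at a launch site $y\in x+Q_r$, the trial continues until the walk leaves $y+\mathcal D$. The trial *succeeds* if this exit is at height at least $y\cdot\ell+2L$.

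During one trial, the walk moves by at most $3L^2$ in sup norm, and descends at most $C\sqrt L$ below its starting height. So the first $N=\lfloor L^{1/4}\rfloor$ trials stay in $Q_{L^3}$ and above height $-L$. Each succeeds with conditional probability at least $p/8$, and a success takes the walk above height $L$. Hence $\pi(L)\le L^{-M-1}+(1-p/8)^N$. ∎

## 7. Exponential decay: proof of (c)

In uniformly elliptic environments, polynomial exit estimates imply (T) by [BDR, GR]. Campos and Ramírez [CR] obtain stretched exponential decay under weaker ellipticity. Here Proposition 5 allows a direct proof of exponential decay.

We first control sideways motion by a standard argument with tilted records (compare [Si, O]).

**Lemma 9.** *For $L\ge1$,*
$$P\big(|X_n\cdot\ell|\le6L\text{ for all }n\le T_{Q_{L^3}}\big)\le C\exp(-cL^2).$$

*Proof.* We may assume that $L$ is large. Choose $\delta\in(0,1)$ such that $\ell_e=\ell+\delta e$ satisfies $\ell_e\cdot\Delta>0$ for each unit lattice vector $e$. On the event in question, some $X\cdot\ell_e$ reaches $\delta L^3-6L$ while the walk is still in the slab $\{|x\cdot\ell|\le6L\}$.

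Fix $e$. By (F1) and (1), there are $c,K>0$ such that, with probability at least $c$, the walk reaches height $13L$ while keeping $0\le X\cdot\ell_e\le KL$.

Let $\sigma_i$ be the first time that $X\cdot\ell_e\ge2iKL$. The environment in $\{x\cdot\ell_e\ge X_{\sigma_i}\cdot\ell_e\}$ has not been used before $\sigma_i$. So, given the path up to $\sigma_i$, with probability at least $c$ the walk gains height $13L$ before $\sigma_{i+1}$. It then cannot have stayed in the slab. Iterate over the indices with $2(i+1)KL\le\delta L^3-6L$; their number is of order $L^2$. ∎

**Lemma 10.** *There are constants $C_1,x_*>0$ with the following property. If $x_*\le x\le L$ and $\pi(L)\le\exp(-x)$, then*
$$\pi(L')\le\exp\big(-2x+2x^{1-\beta/4}+C_1\log L\big)\quad\text{for all }L'\in[2L+L^{2/3},\,5L].$$

*Proof.* Put $R=\lceil\sqrt x\rceil$, $\varepsilon=\exp(-x^{1-\beta/4})$ and $h=L^{2/3}/2$. If $x_*$ is large, then $\sqrt d\,R+2<h<L$, and Proposition 5 gives
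$$\mathbb P(\theta_R(0)\le\varepsilon)\le\exp(-cx^{1+\beta/4})\le\exp(-2x).\tag{14}$$

Let $\chi(y)$ be the $P_y^\omega$-probability that $(X-y)\cdot\ell$ enters $(-\infty,-L]$ before $[h,\infty)$. Then $\mathbb E\chi(y)\le\pi(L)$. For $s\ge0$, put
$$\Lambda_s=\{y\in Q_{L^3}:-s-1<y\cdot\ell\le-s\},\qquad\Xi_s=\sum_{y\in\Lambda_s}\chi(y).$$
An *$s$-descent* is a segment of the walk that starts in $\Lambda_s$, stays at heights at most $-s$, and ends at height at most $-s-L-1$.

Suppose that $\theta_R>\varepsilon$ on $Q_{L^3}$. We claim that, for every starting point $z$,
$$P_z^\omega(\text{an $s$-descent occurs})\le\Xi_s/\varepsilon.\tag{15}$$
Fix $y\in\Lambda_s$. Let $S_1=H_y$, and let $S_{i+1}$ be the first return to $y$ after the first exit from $y+Q_R$ following $S_i$. The expected number of finite $S_i$ is at most $1/\theta_R(y)$.

Suppose a descent starts from $y$ at time $t$, and let $S_i$ be the last of these times with $S_i\le t$. The walk stays in $y+Q_R$ during $[S_i,t]$. So the path from time $S_i$ realizes the event defining $\chi(y)$. The strong Markov property at the times $S_i$, followed by a sum over $y$, proves (15).

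Now take $s=L+h+1$. Suppose the walk reaches height at most $-L'$ without leaving $Q_{L^3}$. It completes a $0$-descent at the first time its height is at most $-L-1$. Since $L'\ge s+L+1$, it performs an $s$-descent after that time. By (15) and the strong Markov property, this has quenched probability at most $\varepsilon^{-2}\Xi_0\Xi_s$.

The variable $\Xi_0$ depends only on sites of height greater than $-L-1$. The variable $\Xi_s$ depends only on sites of height less than $-L-1$. They are therefore independent. With (14) and Lemma 9, we obtain
$$\pi(L')\le\varepsilon^{-2}|Q_{L^3}|^2\pi(L)^2+|Q_{L^3}|\exp(-2x)+C\exp(-cL^2).$$
Since $x\le L$, this proves the lemma. ∎

*Proof of (c).* Take $L_0$ large and $x_0=4C_1\log L_0$. By Proposition 8, $\pi(L_0)\le\exp(-x_0)$. Define
$$L_{k+1}=2L_k+L_k^{2/3},\qquad x_{k+1}=2x_k-2x_k^{1-\beta/4}-C_1\log L_k .$$
Then $2^kL_0\le L_k\le3^kL_0$, and $L_k/2^k$ is bounded because $\sum_kL_k^{-1/3}<\infty$.

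As long as the $x_k$ are positive, they satisfy $x_k\le2^kx_0$. So the total decrease of $x_k/2^k$ is at most
$$x_0^{1-\beta/4}\sum_{k\ge0}2^{-k\beta/4}+C_1\log(3L_0),$$
which is at most $x_0/2$ for large $L_0$. By induction, $x_*\le2^{k-1}x_0\le x_k\le L_k$ for all $k$.

Lemma 10 now gives, again by induction, $\pi(L)\le\exp(-x_{k+1})$ for all $L\in[L_{k+1},L_{k+2}]\subset[L_{k+1},5L_k]$. Hence
$$\pi(L)\le C\exp(-cL).$$

Finally, let $L\ge1$, and suppose that the walk reaches height at most $-L$. Its maximal height before the first such time is either less than $L$, or lies in $[J,2J)$ for some $J=2^jL$, $j\ge0$. The first case has probability at most $\pi(L)$.

In the second case, either the event of Lemma 9 occurs at scale $J$, or the first site $y$ of height at least $J$ lies in $Q_{J^3}$. From that site, the walk loses height $J$ before gaining height $J$. A union bound over $y$ and the quenched Markov property give
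$$P(\exists n:X_n\cdot\ell\le-L)\le\pi(L)+\sum_{J=2^jL,\ j\ge0}\Big(C\exp(-cJ^2)+|Q_{J^3}|\,\pi(J)\Big)\le C\exp(-cL).$$

Condition (T) in direction $\ell$ asks for exponential decay of the probability of leaving a slab backwards, for all directions in a neighbourhood of $\ell$. It follows because $\{\ell:\ell\cdot\Delta>0\}$ is open. ∎

**Remark.** I recall work of A. Perrel and C. Sabot that constructs an invariant measure seen from the particle for $d=2$, assuming $(T')$ and $\kappa>1$. It rests on a finite-graph identity for hitting probabilities that is close in spirit to Lemma 2. I cite it from memory, and no result of that work is used above.
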